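\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H^2}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\tE}{\widetilde E}
\newcommand{\tA}{\widetilde A}
\newcommand{\wstar}{\stackrel{*}{\rightharpoonup}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
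\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gen}{genus}

\title[Spherical vesicles as ground states]{Large-mass ground states of two oppositely charged phases: bending energy and spherical vesicles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two disjoint subsets of $\R^3$ of volume $m$ carry opposite uniform charges. We minimize, over both sets, the sum of their Coulomb energy and the perimeter of the positive one. We prove that for all sufficiently large $m$ the minimizer is unique up to translations and is exactly a spherical bilayer vesicle, as conjectured by Du, Scott and Xu. Along the way we determine the optimal energy per unit mass of the general copolymer--homopolymer functional, and we derive Helfrich's bending energy as the next-order term, with no assumption on the geometry of the competitors.
\end{abstract}

\maketitle

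\section{Introduction}

Amphiphilic molecules in a solvent assemble into bilayers, and large bilayers close up into vesicles. Membrane theories in the tradition of Helfrich \cite{Hel} take the bilayer for granted and assign a bending energy to a surface. Here we derive both the bilayer and the vesicle from an energy which contains only surface tension and Coulomb interaction.

Two disjoint sets $U,V\subset\R^3$ with charge densities $+1$ and $-1$ have the Coulomb energy
\[
 I(U,V):=\int_{\R^3}\int_{\R^3}\frac{u(x)u(y)}{4\pi|x-y|}\dd x\dd y,\qquad u:=\chi_U-\chi_V .
\]
Bonacini, Kn\"upfer and R\"oger \cite{BKR} minimized $I$ over $V$ with $U$ fixed, and found that the optimal $V$ neutralizes and screens $U$. They had in view the problem in which $U$ is free as well and carries a surface tension $\sigma$, that is, the minimization of
\begin{equation}\label{eq-F}
 F(U,V):=\sigma P(U)+I(U,V)\qquad\text{subject to }|U|=|V|=m ,
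\end{equation}
where $P$ is the perimeter. One may think of $U$ as the hydrophobic tails, of $V$ as the hydrophilic heads, and of $I$ as the effect of the bonds between them. The energy \eqref{eq-F} is the case $c_0=c_2=0$ of the functional
\begin{equation}\label{eq-blend}
 c_0P(U\cup V)+c_1P(U)+c_2P(V)+I(U,V)
\end{equation}
for copolymer--homopolymer blends \cite{CR,GP}.

Bonacini and Kn\"upfer \cite{BK} showed that \eqref{eq-F} has a minimizer for every $m$, and that for small $m$ it is a ball surrounded by a shell. For large $m$ the minimal energy was known to be of order $m$ \cite{GP}, but the constant and the shape of the minimizers were open. Van Gennip and Peletier \cite{GP} expected the energy per unit mass in \eqref{eq-blend} to be governed by lamellae, and in \cite{BK} a flat bilayer, cut off at a large distance, was proposed as the minimizer of \eqref{eq-F}. On the basis of asymptotics for radial configurations and of simulations, Du, Scott and Xu \cite{DSX} conjectured instead that the minimizer is a \emph{spherical vesicle} (or liposome): a spherical shell $U$, coated on both sides by shells of $V$. They also conjectured that the energy in excess of the planar value converges to a Helfrich energy.

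Our main result, Theorem~\ref{thm-vesicle}, proves the vesicle conjecture for \eqref{eq-F}. It is an exact statement for every large $m$. All smooth closed bilayers of diameter comparable to $\sqrt m$ have the same energy up to a bounded amount, so the proof has to go through three levels of precision.

At order $m$, we write the energy as the planar value plus nonnegative remainders. One of them counts the short segments that cross $\p U$ twice. This gives the optimal energy per unit mass of \eqref{eq-blend} for all surface tensions (Theorem~\ref{thm-ratio}). At order one, we show that the remainders control the curvature of a regularized interface and together produce Helfrich's energy (Theorem~\ref{thm-bending}). For minimizers the round sphere uses up all the available energy, which leaves nothing for rims, pores, necks or droplets. Hence $\p U$ consists of two nested, nearly round surfaces. Finally, we transplant onto these surfaces the exact potentials of spherical monolayers, and obtain a lower bound which only concentric spheres can attain. In this last step the screening theorem of \cite{BKR} provides the coercivity that we need.

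\medskip
\textbf{Related work.}
The closest result is Reggiani's recent proof \cite{Reg} that lamellae minimize the two-phase Ohta--Kawasaki energy at equal volume fractions. The kernel $k$ below, its combination with the translation inequality in $BV$, and the fact that the resulting defect vanishes only on stripes all appear there. Proposition~\ref{prp-excess} is a three-phase counterpart of his identity. In our setting $u$ is not binary and $P(V)$ is not controlled, so we use a trial potential built from $U$ alone. The vesicle is selected by the size of the defect where it does not vanish, and most of the paper is concerned with this.

For a variant of \eqref{eq-F} with a Wasserstein distance in place of $I$, Peletier and R\"oger \cite{PR} derived the elastica energy in the plane; see \cite{LPR} for three dimensions. Muratov, Novaga and Simon \cite{MNS} obtained the elastica from a critical difference of a local and a nonlocal perimeter in the plane, which is analogous to our functional $W$. The reduction to almost minimizers of the perimeter follows the idea of the selection principle of Cicalese and Leonardi \cite{CL}. The last step uses the rigidity estimate of De Lellis and M\"uller \cite{DM}.

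\medskip
\textbf{Structure of the paper.}
Section~\ref{sec-setting} states the results. The energy identity is proved in Section~\ref{sec-excess}, the interface is regularized in Section~\ref{sec-reg}, and the bending energy is derived in Section~\ref{sec-bending}. Sections~\ref{sec-structure} and~\ref{sec-symmetry} deal with minimizers. The computations for radial configurations are collected in the Appendix.

\medskip
\textbf{Notation.}
Balls in $\R^3$ and discs in $\R^2$ are denoted by $B_r(x)$ and $D_r(x')$, where $x=(x',x_3)$, and the center is omitted if it is the origin. For a surface, $A$ is the second fundamental form, $A^\circ$ its trace-free part, $H=\tr A$ and $K=\frac12(|H|^2-|A|^2)$. For varifolds, $A$ and $H$ are vector valued. As scalars they refer to the outer normal $\nu$, with $H=2$ on the unit sphere. Surface integrals are taken with respect to $\Ha$.

\section{Setting and main results}\label{sec-setting}

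A pair $(U,V)$ is \emph{admissible} if $U$ and $V$ are disjoint sets of finite measure and $P(U)<\infty$. We write $\Omega_0:=\R^3\setminus(U\cup V)$ for the neutral region and $\phi:=\frac1{4\pi|\cdot|}*u$ for the potential, so that $-\Delta\phi=u$ and $I(U,V)=\int|\nabla\phi|^2$. A dilation by $t$ multiplies $P$ by $t^2$ and $I$ by $t^5$, so the value of $\sigma$ is only a choice of units. We take
\[
 \sigma=\tfrac43 ,
\]
for which the best planar bilayer $VUV$ has layers of thickness $1,2,1$. We study
\begin{equation}\label{eq-min}
 e(m):=\min\bigl\{F(U,V)\ :\ (U,V)\text{ admissible},\ |U|=|V|=m\bigr\}.
\end{equation}
Two known results on this problem will be used.
\begin{itemize}
\item[(K1)] If $U$ is bounded and open, then $I(U,\cdot)$ has a unique minimizer $V$ among the sets of finite measure disjoint from $U$, and $|V|=|U|$. If $\p U$ is Lipschitz, then $\phi\ge0$ and $V=\{\phi>0\}\setminus\overline U$ up to a null set \cite[Theorems 2.1 and 2.3]{BKR}.
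\item[(K2)] The minimum in \eqref{eq-min} is attained. For every minimizer, $U$ is, up to a null set, bounded and open with smooth boundary \cite[Theorems 3.1 and 3.2]{BK}.
\end{itemize}

\begin{theorem}[Minimizers are spherical vesicles]\label{thm-vesicle}
There is $m_*>0$ such that for every $m\ge m_*$ the minimizer of \eqref{eq-min} is unique up to translations and null sets, and is given by
\[
 U=B_{r_2}\setminus B_{r_1},\qquad V=(B_{r_1}\setminus B_{r_0})\cup(B_{r_3}\setminus B_{r_2}).
\]
With $R:=\sqrt{m/8\pi}$, the radii $r_0,r_1,r_2,r_3$ are $R-2,\,R-1,\,R+1,\,R+2$ up to errors $O(R^{-1})$, and
\[
 e(m)=2m+\frac{112\pi}{15}+O\Bigl(\frac1m\Bigr).
\]
\end{theorem}

The leading term can be identified for the whole family \eqref{eq-blend}. It agrees with the one-dimensional value found in \cite{GP}.

\begin{theorem}[Optimal energy per unit mass]\label{thm-ratio}
Let $c_0,c_1,c_2\ge0$ with $c_1+c_2>0$. If $U,V$ are disjoint and $|U|=|V|=m$, then the energy \eqref{eq-blend} is at least $(9/2)^{1/3}(c_1+c_2)^{2/3}\,m$. As $m\to\infty$, this bound is attained up to an error $O(m^{2/3})$.
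\end{theorem}

To describe the next order we introduce the \emph{excess}
\[
 \EE(U,V):=F(U,V)-2|U|,
\]
and the rescaled mass $\mathfrak m_{\e,U}$, the measure given by $\int g\dd\mathfrak m_{\e,U}=\e^2\int_Ug(\e x)\dd x$. If $S$ is an integral $2$-varifold with weight $\|S\|$ and with generalized second fundamental form $A\in L^2(\|S\|)$ in the sense of \cite{Hut}, we set
\[
 \BB(S):=\frac4{15}\int\bigl(2|H|^2-K\bigr)\dd\|S\|=2\int Q(A)\dd\|S\|,\qquad Q(A):=\frac{|H|^2}5+\frac{|A|^2}{15}.
\]

\begin{theorem}[Bending energy]\label{thm-bending}\
\begin{enumerate}
\item Let $\e_n\to0$, and let $(U_n,V_n)$ be admissible with $\e_n^2|U_n|+\EE(U_n,V_n)$ bounded. Then, along a subsequence, $\mathfrak m_{\e_n,U_n}\wstar2\|S\|$ for a compactly supported integral $2$-varifold $S$ with $A\in L^2(\|S\|)$, and $\liminf_n\EE(U_n,V_n)\ge\BB(S)$.
\item Let $S$ be a smooth closed embedded surface. For small $\e$ there are admissible pairs with $|U_\e|=|V_\e|=2\e^{-2}\Ha(S)$ such that $\mathfrak m_{\e,U_\e}\wstar2\|S\|$ and $\EE(U_\e,V_\e)\to\BB(S)$ as $\e\to0$.
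\end{enumerate}
\end{theorem}

Thus the excess $\Gamma$-converges to $\BB$ at every smooth closed embedded surface. The value of $\BB$ on a round sphere is $112\pi/15$, in agreement with the computation for radial configurations in \cite{DSX}.

\begin{remark}
The threshold $m_*$ comes from a compactness argument and is not explicit. The conjectures of \cite{DSX} also concern phases with unequal charge densities, which we do not treat.
\end{remark}

\section{An identity for the excess}\label{sec-excess}

For $\mu\ge0$ and $\psi\in H^1(\R^3)\cap L^1(\R^3)$ let
\[
 M_\mu(U,\psi):=\int_{\R^3}\bigl(|\nabla\psi|^2+2|\psi-\mu\chi_U|\bigr)\dd x .
\]
All our lower bounds come from choosing a trial potential $\psi$ in the next lemma.

\begin{lemma}\label{lem-dual}
If $(U,V)$ is admissible and $0\le\psi\le\mu$, then
\[
 F(U,V)-2\mu|U|=\sigma P(U)-M_\mu(U,\psi)+\int_{\R^3}|\nabla(\phi-\psi)|^2+2\int_{\Omega_0}\psi .
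\]
\end{lemma}

\begin{proof}
We have $I(U,V)=\int|\nabla(\phi-\psi)|^2+2\int u\psi-\int|\nabla\psi|^2$, and $\int|\psi-\mu\chi_U|=\mu|U|-\int u\psi+\int_{\Omega_0}\psi$.
\end{proof}

Our first choice of $\psi$ is a convolution. Let
\[
 j(z):=\frac{\chi_{B_1}(z)}{2\pi|z|},\qquad k(z):=\frac{\chi_{B_2}(z)}{4\pi|z|},\qquad \psi_U:=j*\chi_U,\qquad w:=\phi-\psi_U .
\]
Then $\int j=1$, $\int k=2$, and $\int k(z)|z\cdot\nu|\dd z=\sigma$ for every unit vector $\nu$. For $|t|<1$,
\begin{equation}\label{eq-marg}
 \int_{\R^2}j(z',t)\dd z'=1-|t|,\qquad\int_{\R^2}j(z',t)|z'|^2\dd z'=\frac13-t^2+\frac23|t|^3 .
\end{equation}
Let $n_U(x,z)$ be the number of points of the reduced boundary $\p^*U$ on the open segment with endpoints $x\pm z/2$, and put
\[
 \omega_U(x):=\int k(z)\,2\Bigl\lfloor\frac{n_U(x,z)}2\Bigr\rfloor\dd z,\qquad W(U):=\int_{\R^3}\omega_U\ \ge 0 .
\]
By the area formula, $\int n_U(x,z)\dd x=\int_{\p^*U}|z\cdot\nu|$. By slicing, for almost every $(x,z)$ the number $n_U(x,z)$ is odd if and only if $\chi_U(x+z/2)\ne\chi_U(x-z/2)$. Therefore
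\begin{equation}\label{eq-W}
 W(U)=\sigma P(U)-P_k(U),\qquad P_k(U):=\iint k(z)|\chi_U(x+z)-\chi_U(x)|\dd x\dd z .
\end{equation}
Note that $|P_k(U)-P_k(U')|\le4|U\triangle U'|$.

\begin{proposition}[Decomposition of the excess]\label{prp-excess}
For every admissible pair,
\[
 \EE(U,V)=W(U)+\int_{\R^3}|\nabla w|^2+2\int_{\Omega_0}\psi_U\ \ge0 .
\]
\end{proposition}

\begin{proof}
The Fourier transforms of the kernels are $\hat j(\xi)=2(1-\cos|\xi|)/|\xi|^2$ and $\hat k(\xi)=2\sin^2|\xi|/|\xi|^2$. Hence $\psi_U\in H^1$ and
\[
 |\xi|^2\hat j^2+4(1-\hat j)=2(2-\hat k).
\]
Since $0\le\psi_U\le1$ and $\int\psi_U=|U|$, we have $\int|\psi_U-\chi_U|=2\int\chi_U(\chi_U-j*\chi_U)$. Also $P_k(U)=2\int\chi_U(2\chi_U-k*\chi_U)$. Plancherel's theorem thus gives $M_1(U,\psi_U)=P_k(U)$, and the claim follows from Lemma~\ref{lem-dual} and \eqref{eq-W}.
\end{proof}

For upper bounds we use that $I(U,V)\le\int|\mathbf v|^2$ for every $\mathbf v\in L^2(\R^3;\R^3)$ with $\operatorname{div}\mathbf v=u$.

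\begin{proof}[Proof of Theorem~\ref{thm-ratio}]
By scaling we may assume $c_1+c_2=\sigma$, and the asserted bound is then $2m$. The energy \eqref{eq-blend} is at least $\frac{c_1}\sigma F(U,V)+\frac{c_2}\sigma F(V,U)\ge2m$, where a term with zero coefficient is omitted.

Conversely, take a box of volume $2m$, with sides comparable to $m^{1/3}$ and height in $4\mathbb N$, and fill it with horizontal bilayers $VUV$ of thicknesses $1,2,1$. Then $P(U)$ and $P(V)$ equal $m+O(m^{2/3})$, and $P(U\cup V)=O(m^{2/3})$. The field $\mathbf v=e_3\int_{-\infty}^{x_3}u$ gives $I\le\frac23m$.
\end{proof}

\section{Regularization of the interface}\label{sec-reg}

We call $E\subset\R^3$ a \emph{$\Lambda$-minimizer} if $P(E;B)\le P(E';B)+\Lambda|E\triangle E'|$ whenever $B$ is a unit ball and $E\triangle E'\Subset B$. We use the following classical facts \cite[Chapters 21, 26 and 28]{Mag}. In $\R^3$, a $\Lambda$-minimizer is equivalent to an open set with $C^1$ boundary. Every sequence of $\Lambda$-minimizers has a subsequence which converges in $L^1_{\rm loc}$ to a $\Lambda$-minimizer, and the boundaries converge locally in $C^1$ with multiplicity one. Consequently there is $r=r(\Lambda)\in(0,\frac1{100})$ such that, in coordinates with origin at any $y\in\p E$ and $e_3=\nu(y)$,
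\begin{equation}\label{eq-chart}
 E=\{x_3<h(x')\}\ \text{ in }D_{10r}\times(-10r,10r),\qquad|\nabla h|\le\tfrac1{100}.
\end{equation}
In particular, $\Lambda$-minimizers of finite measure are bounded. In this section constants depend only on $\Lambda$.

\begin{lemma}[Selection]\label{lem-select}
For every set $U$ of finite measure and perimeter there is a bounded $7$-minimizer $E$, possibly empty, with $W(E)+|E\triangle U|\le W(U)$.
\end{lemma}

\begin{proof}
We minimize $W(E)+5|E\triangle U|$ among sets of finite measure. Since $W\ge0$, a minimizing sequence $E_i$ has bounded volume, and by \eqref{eq-W} bounded perimeter. So we may assume $E_i\to E$ in $L^1_{\rm loc}$. As $E$ and $U$ have finite measure, $|E_i\triangle U|=|E\triangle U|+|E_i\triangle E|+o(1)$. Together with $P_k(E_i)\le P_k(E)+4|E_i\triangle E|$ and the lower semicontinuity of $P$, this shows that $E$ is a minimizer. Comparison with $U$ gives the inequality, and comparison with any $E'$ gives $\sigma P(E)\le\sigma P(E')+9|E\triangle E'|$.
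\end{proof}

The link between $\omega_E$ and curvature is the following estimate.

\begin{lemma}[Double crossings of a graph]\label{lem-graph}
Let $\ell\sqrt{1+\eta^2}\le2$. Suppose that $\p^*E$ contains the graph of $h\in C^1(D_{\ell/2}(x'))$, and that $|\nabla h|\le\eta$. Put $s_{z'}(t):=z'\cdot\nabla h(x'+tz')$, and let $\Var$ denote the variance for $t$ uniform in $(-\frac12,\frac12)$. Then
\[
 \int_{|x_3-h(x')|\le\eta\ell}\omega_E(x',x_3)\dd x_3\ \ge\ \frac1{\sqrt{1+\eta^2}}\int_{D_\ell}\frac{\Var s_{z'}}{4\pi|z'|}\dd z' .
\]
\end{lemma}

\begin{proof}
We keep only those $z$ with $|z'|<\ell$ and $|z_3|\le\eta|z'|$. For them $k(z)\ge(4\pi|z'|\sqrt{1+\eta^2})^{-1}$. The number $n_E(x,z)$ is at least the number $n'$ of solutions $t\in(-\frac12,\frac12)$ of $G(t):=h(x'+tz')-tz_3=x_3$, and $n'=0$ unless $|x_3-h(x')|\le\eta\ell$. For almost every $x_3$, $n'$ is odd exactly when $x_3$ lies between $G(-\frac12)$ and $G(\frac12)$. Hence
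\[
 \int2\lfloor n'/2\rfloor\dd x_3=\int|G'|\dd t-\Bigl|\int G'\dd t\Bigr|=\int|s_{z'}-z_3|\dd t-\Bigl|\int s_{z'}\dd t-z_3\Bigr| .
\]
Since $\int_{-T}^T|s-z_3|\dd z_3=T^2+s^2$ for $|s|\le T$, the integral of the right-hand side over $|z_3|\le\eta|z'|$ equals $\Var s_{z'}$.
\end{proof}

Fix a smooth radial probability density $\vartheta$ which is positive in $B_r$ and zero outside. For a $\Lambda$-minimizer $E$ we set
\[
 \Sigma:=\p E,\qquad\tE:=\{\vartheta*\chi_E>\tfrac12\},\qquad\tS:=\p\tE ,
\]
and denote by $\tA$ the second fundamental form of $\tS$. A \emph{stack} is a set whose boundary consists of parallel planes at mutual distances at least $2$.

\begin{lemma}[Smoothing]\label{lem-smooth}\
\begin{enumerate}
\item $\tS$ is smooth and lies within distance $r$ of $\Sigma$. In each chart \eqref{eq-chart}, restricted to $D_{2r}\times(-2r,2r)$, the set $\tE$ is the subgraph of a function $\tilde h$ with $|\tilde h-h|\le\frac r{100}$ and $|\nabla\tilde h|\le\frac1{100}$. In particular, the components of $\Sigma$ and $\tS$ correspond to each other, and their areas are locally comparable.
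\item For every $y\in\tS$,
\begin{equation}\label{eq-curv}
 |\tA(y)|^2+\int_{\tS\cap B_r(y)}\dist(\cdot,\Sigma)^2\le C\int_{B_2(y)}\omega_E .
\end{equation}
\item If $E_n$ are $\Lambda$-minimizers and $\omega_{E_n}\to0$ in $L^1_{\rm loc}$, then a subsequence converges to a stack. The surfaces $\Sigma_n$ and $\tS_n$ converge to its boundary, locally in $C^1$ and in $C^2$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $v:=\vartheta*\chi_E$. At distance at least $r$ from $\Sigma$ we have $v=\chi_E$. In the cylinder $\mathcal C:=D_{2r}\times(-2r,2r)$ of a chart,
\[
 \nabla v(x)=\int\vartheta\bigl(x'-\xi,x_3-h(\xi)\bigr)\,(\nabla h(\xi),-1)\dd\xi .
\]
So $|\nabla'v|\le-\frac1{100}\p_3v$, and $-\p_3v\ge c>0$ where $|x_3-h(x')|\le r/2$. Comparison with half balls shows that $v<\frac12$ for $x_3>h(x')+\frac r{100}$ and $v>\frac12$ for $x_3<h(x')-\frac r{100}$. The implicit function theorem gives (i).

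(ii) Work in a chart whose origin is within $\frac r{100}$ of $y$, and let $\beta^2:=\int_{B_2(y)}\omega_E$. The left-hand side of \eqref{eq-curv} is bounded by the proof of (i), so we may assume that $\beta$ is small. We have
\[
 \Var s_{z'}\ge\Bigl(\int\operatorname{sign}(t)\,s_{z'}(t)\dd t\Bigr)^2=\bigl(h(x'+\tfrac{z'}2)+h(x'-\tfrac{z'}2)-2h(x')\bigr)^2 .
\]
Lemma~\ref{lem-graph} with $\ell=2r$ therefore yields
\[
 \int_{D_{4r}}\int_{D_r}|h(x'+\xi)+h(x'-\xi)-2h(x')|^2\dd\xi\dd x'\le C\beta^2 .
\]
Let $\vartheta_0$ be an even mollifier supported in $D_r$. Then $\vartheta_0*h-h$ and $\nabla^2(\vartheta_0*h)$ are the integrals of these second differences against $\frac12\vartheta_0$ and $\frac12\nabla^2\vartheta_0$. By Poincar\'e's inequality there is an affine function $l$ with $\|h-l\|_{L^2(D_{4r})}\le C\beta$, and its slope is bounded.

It follows that $v$ differs by $O(\beta)$ in $C^2(\mathcal C)$ from $\vartheta*\chi_{\{x_3<l\}}=v_0(x_3-l(x'))$, where $v_0$ is nonincreasing, $v_0(0)=\frac12$ and $v_0'(0)\le-c$. The relation $v(x',\tilde h(x'))=\frac12$ and its first two derivatives now give, in turn, $|\tilde h-l|\le C\beta$, $|\nabla\tilde h-\nabla l|\le C\beta$ and $|\nabla^2\tilde h|\le C\beta$ on $D_{2r}$. This proves \eqref{eq-curv}.

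(iii) Let $E$ be a subsequential limit. Almost every segment meets $\p E$ transversally, and transversal crossings persist under $C^1$ convergence. So $\omega_E=0$ almost everywhere by Fatou's lemma. By the proof of (ii), $h$ is affine near the origin in each chart of $E$. The components of $\p E$ are thus planes, which are parallel because they are disjoint. Two planes at distance less than $2$ would make $\omega_E$ positive on an open set, so $E$ is a stack. Finally, $\vartheta*\chi_{E_n}\to\vartheta*\chi_E$ locally smoothly, and $\frac12$ is a regular value of the limit, with level set $\p E$.
\end{proof}

\section{Derivation of the bending energy}\label{sec-bending}

We use the following results on smooth closed embedded surfaces in $\R^3$ and their limits.
\begin{itemize}
\item[(V1)] One has $\Ha(\Gamma\cap B_s(x))\le Cs^2\int_\Gamma H^2$ for every ball. If $\Gamma$ is connected, then $\int_\Gamma H^2\ge16\pi$, and the ratio $(\diam\Gamma)^2/\Ha(\Gamma)$ and its inverse are at most $C\int_\Gamma H^2$ \cite[\S1]{Sim93}.
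\item[(V2)] If $\Ha(\Gamma_n)$ and $\int_{\Gamma_n}|A_n|^2$ are bounded, a subsequence converges to an integral varifold $S'$ with $A\in L^2(\|S'\|)$, and $\int_{\Gamma_n}A_n\cdot\Psi(x,T_x\Gamma_n)\to\int A\cdot\Psi\dd S'$ for every continuous tensor field $\Psi$ with compact support \cite{Hut}. In particular, $H=\tr A$ is the mean curvature of $S'$, it is normal, and $|H|^2\le2|A|^2$.
\item[(V3)] If in addition $\Gamma_n=\p E_n$ and $E_n\to E$ in $L^1_{\rm loc}$, then the multiplicity of $S'$ is odd on $\p^*E$ and even elsewhere, up to $\Ha$-null sets \cite{Whi}.
\item[(V4)] A nonzero compactly supported integral $2$-varifold with $H\in L^2$ satisfies $\int|H|^2\ge16\pi$, with equality only for a round sphere of multiplicity one \cite[Proposition 2.1]{LS}.
\end{itemize}

Let $(U_n,V_n)$ be as in Theorem~\ref{thm-bending}(i). Let $E_n$ be bounded $\Lambda$-minimizers, for a fixed $\Lambda$, with $W(E_n)+|E_n\triangle U_n|\le W(U_n)$. Such sets exist by Lemma~\ref{lem-select}. The \emph{defect density}
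\[
 f_n:=\omega_{E_n}+\chi_{E_n\triangle U_n}+|\nabla w_n|^2+2\chi_{\Omega_{0,n}}\psi_{U_n}
\]
satisfies $\int f_n\le\EE(U_n,V_n)\le C$ by Proposition~\ref{prp-excess}. Hence Theorem~\ref{thm-bending}(i) follows from the next, localized, statement.

\begin{proposition}[Localized lower bound]\label{prp-liminf}
We have $\e_n^2(P(U_n)-|U_n|)\to0$. Along a subsequence, $\e_n\tS_n$ and $\e_n\Sigma_n$ converge as varifolds to $2S$, where $S$ is a compactly supported integral varifold with $A\in L^2(\|S\|)$. Moreover $\mathfrak m_{\e_n,U_n}\wstar2\|S\|$, and
\begin{equation}\label{eq-liminf}
 \liminf_{n\to\infty}\int g(\e_nx)f_n(x)\dd x\ge2\int g\,Q(A)\dd\|S\|\qquad\text{for all }g\in C_c(\R^3),\ g\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $n$; the symbol $o(1)$ refers to $n\to\infty$.

\smallskip
\emph{Step 1: compactness.} Let $\bar P,\bar I,\bar m$ be subsequential limits of $\e^2P(U)$, $\e^2I(U,V)$ and $\e^2|U|$. Proposition~\ref{prp-excess}, applied to $(tU,tV)$, gives $\sigma\bar Pt^2+\bar It^5\ge2\bar mt^3$ for all $t>0$, with equality at $t=1$. Differentiating at $t=1$ we find $\bar P=\bar m$. By \eqref{eq-W}, $P(E)-P(U)$ is bounded, and so
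\begin{equation}\label{eq-PV}
 P(E)=|E|+o(\e^{-2}).
\end{equation}
By Lemma~\ref{lem-smooth} and (V1),
\begin{equation}\label{eq-growth}
 \Ha(\tS)\le C\e^{-2},\qquad\int_{\tS}|\tA|^2\le C,\qquad\Ha(\tS\cap B_s(x))\le Cs^2\quad\text{for all }x,s .
\end{equation}
Also by (V1), $\e\tS$ has a bounded number of components, each of bounded diameter. By (V2) a subsequence converges to a compactly supported integral varifold. Since $|\e\tE|=O(\e)$, (V3) shows that this limit has the form $2S$ with $S$ integral.

\smallskip
\emph{Step 2: good points.} Call a point \emph{good} if the integral of $f$ over the ball of radius $\e^{-1/2}$ around it is at most $\e^{1/2}$, and \emph{very good} if this holds with radius $2\e^{-1/2}$. By \eqref{eq-growth} and Fubini's theorem, the points of $\tS$ or $\Sigma$ that are not very good have area $O(\e^{-3/2})=o(\e^{-2})$. Let $G$ be the set of good points of $\tS$.

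Fix $L\ge10$ and $b\in(\frac12,1)$. At $y\in G$ use coordinates with origin $y$ and with $e_3$ equal to the outer normal $\tilde\nu(y)$ of $\tE$. Lemma~\ref{lem-smooth}(iii) implies the following, uniformly in $y\in G$.
\begin{itemize}
\item[(G)] In $B_{5L}$, the surfaces $\Sigma$ and $\tS$ are $o(1)$-close, in $C^1$ and $C^2$ respectively, to the boundary of one horizontal stack. In $D_{2L}\times(-1-b,1+b)$, the sets $E$ and $\tE$ are subgraphs of functions $h$ and $\tilde h$ whose $C^1$ norms are $o(1)$.
\end{itemize}
In particular, the map $(y,t)\mapsto y-t\tilde\nu(y)$ is injective on $G\times(-b,b)$ and has Jacobian $1+o(1)$. Each of these normal segments meets $\Sigma$ once, at $t=o(1)$ and almost orthogonally, and every very good point of $\Sigma$ is obtained in this way. So $\e\Sigma\to2S$ as well, and $\Ha(G)=P(E)+o(\e^{-2})$. The image of $G\times(1-b,b)$ lies in $E$, and by \eqref{eq-PV} it fills $E$ up to a volume $(C(1-b)+o(1))\e^{-2}$. As $b$ is arbitrary and $|E\triangle U|\le C$, we obtain $\mathfrak m_{\e,U}\wstar2\|S\|$.

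\smallskip
\emph{Step 3: the averaged curvature.} Fix a radial probability density $\theta_1\in C_c^\infty(D_1)$ and put $\theta:=L^{-2}\theta_1(\cdot/L)$. From now on, constants $C$ do not depend on $L$, whereas $C_L$ and $o(1)$ may. For $y\in G$, in the coordinates of (G), let
\[
 N=N(y):=L^{-2}\int_{B_{2L}(y)}f=o(1),\qquad\Xi=\Xi(y):=\int\theta\,\nabla^2\tilde h\dd x' .
\]
From \eqref{eq-curv}, and from $\tilde h(0)=0$, $\nabla\tilde h(0)=0$, we get
\begin{equation}\label{eq-hbounds}
 \int_{D_{L+1}}\bigl(|\nabla^2\tilde h|^2+|h-\tilde h|^2\bigr)\le CL^2N,\qquad\int_{D_{L+1}}h^2\le C_LN .
\end{equation}
For $|\xi|\le1$ we have $\|\nabla^2\theta\|_{L^2}+\|\theta(\cdot-\xi)-\theta\|_{L^2}\le CL^{-2}$. Replacing $h$ by $\tilde h$ and integrating by parts, we deduce
\begin{equation}\label{eq-key}
 |\Xi|\le C\sqrt N,\qquad\Bigl|\int h\,\nabla^2\theta(\cdot-\xi)\dd x'-\Xi\Bigr|\le\frac CL\sqrt N\quad\text{for }|\xi|\le1 .
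\end{equation}

\smallskip
\emph{Step 4: the contribution of $\omega_E$.} Let $|z'|<2$. By Cauchy--Schwarz, $\Var s_{z'}\ge12(\int ts_{z'}\dd t)^2$. Integrating by parts in $x'$ and in $t$, and using \eqref{eq-key},
\begin{align*}
 \int\theta\int_{-1/2}^{1/2}ts_{z'}\dd t\dd x'&=\frac12\int_{-1/2}^{1/2}\Bigl(\frac14-t^2\Bigr)\int h(x')\,\nabla^2\theta(x'-tz')[z',z']\dd x'\dd t\\
 &=\frac1{12}\,\Xi[z',z']+O\bigl(\sqrt N/L\bigr).
\end{align*}
We apply Lemma~\ref{lem-graph} with $\eta=o(1)$ and $\ell=2/\sqrt{1+\eta^2}$, multiply by $\theta$, integrate, and use Jensen's inequality. Since
\[
 \int_{D_2}\frac{\Xi[z',z']^2}{48\pi|z'|}\dd z'=\frac{(\tr\Xi)^2+2|\Xi|^2}{30},
\]
the result is
\begin{equation}\label{eq-geo}
 \int_{\{|x_3|<b\}}\theta\,\omega_E\dd x\ge\frac{(\tr\Xi)^2}{30}+\frac{|\Xi|^2}{15}-\Bigl(\frac CL+o(1)\Bigr)N .
\end{equation}

\smallskip
\emph{Step 5: the contribution of $w$.} Fix an even function $q\in C_c^\infty(-b,b)$, $q\not\equiv0$, on which constants may now depend. Put $\zeta(x):=\theta(x')q(x_3)$ and $Z:=2\zeta+j*\Delta\zeta$. Since $u=2\chi_U-1+\chi_{\Omega_0}$,
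\[
 \int\nabla w\cdot\nabla\zeta=\int_UZ-\int\zeta+\int_{\Omega_0}\zeta .
\]
For the half-space $\Pi:=\{x_3<0\}$, \eqref{eq-marg} gives $-\Delta(j*\chi_\Pi)=2\chi_\Pi-1$ in $\{|x_3|<1\}$, so that $\int\zeta=\int_\Pi Z$. By (G) and the smallness of $|(E\triangle U)\cap B_{2L}|$, we have $\psi_U\ge\frac14(1-b)^2$ on $\supp\zeta$ for large $n$. Thus $|\int_{\Omega_0}\zeta|\le C_LN$. Replacing $U$ by $E$ also costs at most $C_LN$. On $\supp Z$ the set $E$ is the subgraph of $h$, so by \eqref{eq-hbounds}
\begin{equation}\label{eq-test}
 \Bigl|\int\nabla w\cdot\nabla\zeta-\int h(x')Z(x',0)\dd x'\Bigr|\le C_LN=o(1)\sqrt N .
\end{equation}
By \eqref{eq-marg}, $\int j(z)q''(z_3)\dd z=-2q(0)$. Hence
\[
 Z(x',0)=\int j(z)\Bigl[q''(z_3)\bigl(\theta(x'-z')-\theta(x')\bigr)+q(z_3)\Delta\theta(x'-z')\Bigr]\dd z .
\]
Terms odd in $z'$ integrate to zero, so by Taylor's formula the difference $\theta(x'-z')-\theta(x')$ may be replaced by $\int_0^1(1-t)\nabla^2\theta(x'-tz')[z',z']\dd t$. Then \eqref{eq-key} shows that, up to $O(\sqrt N/L)$, the integral $\int hZ(\cdot,0)$ equals
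\[
 \tr\Xi\int j(z)\Bigl(\frac{|z'|^2}4q''(z_3)+q(z_3)\Bigr)\dd z=\tr\Xi\int\Bigl(|t|-\frac12+1-|t|\Bigr)q(t)\dd t=\frac{\tr\Xi}2\int q ,
\]
where we used \eqref{eq-marg} again. On the other hand, $\int\nabla w\cdot\nabla\zeta=\int\theta q'\p_3w+O(\sqrt N/L)$. From \eqref{eq-test} and Cauchy--Schwarz we conclude that
\begin{equation}\label{eq-elec}
 \int_{\{|x_3|<b\}}\theta\,|\nabla w|^2\dd x\ge\alpha(\tr\Xi)^2-\Bigl(\frac CL+o(1)\Bigr)N,\qquad\alpha:=\frac{(\int q)^2}{4\int(q')^2}.
\end{equation}
Note that $\alpha\to\frac16$ if $b\to1$ and $q\to1-t^2$ in $H^1_0(-1,1)$.

\smallskip
\emph{Step 6: summation.} Let $\Theta(y,x):=\theta(x')\chi_{\{|x_3|<b\}}$, computed in the coordinates at $y\in G$. By (G), the average $\bar A(y):=\int_{\tS}\Theta(y,\cdot)\tA$ of the vector-valued form $\tA$ equals $\Xi\otimes e_3+o(1)\sqrt N$. Consider the positive quadratic form $Q_\alpha(A):=(\frac1{30}+\alpha)|\tr A|^2+\frac1{15}|A|^2$. Adding \eqref{eq-geo} and \eqref{eq-elec}, we obtain
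\begin{equation}\label{eq-local}
 \int\Theta(y,x)f(x)\dd x\ge Q_\alpha(\bar A(y))-\Bigl(\frac CL+o(1)\Bigr)N(y)\qquad\text{for }y\in G .
\end{equation}
A point cannot be within distance $b+o(1)$ of two planes of a stack. So by (G), for a given $x$, the points $y\in G$ with $\Theta(y,x)\ne0$ lie on a single, almost flat sheet of $\tS$. Therefore
\begin{equation}\label{eq-overlap}
 \int_G\Theta(y,x)\dd\Ha(y)\le1+o(1)\quad\text{uniformly in }x\in\R^3,
\end{equation}
and the integral equals $1+o(1)$ if $x\in\tS$ is very good. Moreover $\int_GN\le C$ by \eqref{eq-growth}, with $C$ independent of $L$.

Let $\Psi$ be a test field as in (V2), and write $\Psi_\e(y):=\Psi(\e y,T_y\tS)$ and $g_\e(y):=g(\e y)$. The function $x\mapsto\int_G\Theta(\cdot,x)g_\e\Psi_\e$ is bounded, and equals $g_\e\Psi_\e(x)+o(1)$ at very good points of $\tS$. By \eqref{eq-growth}, $\e\int_{\tS}|\tA|$ is bounded, and the points that are not very good contribute $o(1)$ to it. Denoting the bilinear form of $Q_\alpha$ by the same letter, we get from Fubini's theorem and (V2)
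\[
 \e\int_Gg_\e\,Q_\alpha(\bar A,\Psi_\e)=\e\int_{\tS}g_\e\,Q_\alpha(\tA,\Psi_\e)+o(1)\to2\int g\,Q_\alpha(A,\Psi)\dd S .
\]
Now multiply \eqref{eq-local} by $g_\e(y)$, integrate over $G$, and use \eqref{eq-overlap} and $Q_\alpha(\bar A)\ge2\e Q_\alpha(\bar A,\Psi_\e)-\e^2Q_\alpha(\Psi_\e)$. This gives
\[
 \liminf_{n\to\infty}\int g_\e f\ge2\int g\bigl(2Q_\alpha(A,\Psi)-Q_\alpha(\Psi)\bigr)\dd S-\frac CL\|g\|_\infty .
\]
We let $L\to\infty$, then $\Psi\to A$ in $L^2(S)$, and finally $\alpha\to\frac16$. Since $Q_{1/6}=Q$, this proves \eqref{eq-liminf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-bending}(ii)]
Use normal coordinates $y+t\nu(y)$ around $\e^{-1}S$. The Jacobian is $J=1+Ht+Kt^2$, with $H=O(\e)$ and $K=O(\e^2)$. Let
\[
 U:=\{|t|<1\},\qquad V:=\{t_-<t<-1\}\cup\{1<t<t_+\},
\]
where $t_\pm(y)=\pm2+O(\e)$ are determined by $\int_{-H/2}^{t_\pm}uJ\dd t=0$. Then $|U|=|V|$. With $v(t):=J^{-1}\int_{-H/2}^tuJ$, the field $v\nu$ vanishes outside $\{t_-\le t\le t_+\}$ and has divergence $u$.

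Let $p$ be the planar potential, equal to $1-t^2/2$ for $|t|\le1$ and to $\frac12(2-|t|)_+^2$ for $|t|\ge1$. We have $v'=u-vJ'/J$, and $u=-p''$ except within $O(\e)$ of $\pm2$. Hence $v+p'=H(p-\frac12)+O(\e^2)$ for $|t|<2-C\e$, and $v+p'=O(\e)$ everywhere. As $\int_{-2}^2(p-\frac12)^2=\frac8{15}$, an integration by parts gives
\begin{align*}
 \int v^2J\dd t-2\int_{-1}^1J\dd t&=\int(v+p')^2J\dd t+\int\bigl(2pu-(p')^2-2\chi_{(-1,1)}\bigr)J\dd t\\
 &=\frac8{15}H^2-2\int_{-2}^2\bigl(1-\bigl||t|-1\bigr|\bigr)^2J\dd t+O(\e^3)\\
 &=\frac8{15}H^2-\frac83-\frac{44}{15}K+O(\e^3).
\end{align*}
The perimeter contributes $\sigma(J(1)+J(-1))=\frac83+\frac83K$. Integrating over $\e^{-1}S$ we get $\EE(U,V)\le\BB(S)+O(\e)$. Since $|U|=2\e^{-2}\Ha(S)+\frac23\int_SK$, the volume is corrected by multiplying $\e$ by a factor $1+O(\e^2)$. The convergence of the measures is clear, and the matching lower bound is part (i).
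\end{proof}

\section{Bilayer structure of minimizers}\label{sec-structure}

Theorem~\ref{thm-bending}(ii), applied to the unit sphere, gives
\begin{equation}\label{eq-upper}
 e(m)\le2m+\frac{112\pi}{15}+o(1)\qquad\text{as }m\to\infty .
\end{equation}
We first collect uniform estimates for minimizers. Bounds of this type appear in \cite{BK}; with Proposition~\ref{prp-excess} they have a short proof.

\begin{lemma}[Uniform regularity]\label{lem-unif}
Let $(U,V)$ be a minimizer of \eqref{eq-min} with $m$ large, and let $\Sigma=\p U$. Then $\sigma H+4\phi$ is constant on $\Sigma$. With constants independent of $m$, the set $U$ is a $\Lambda$-minimizer, $\Sigma$ satisfies local $C^{2,1/2}$ bounds, and $U$ and $\supp\phi$ lie within distance $C$ of $\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq-upper}, Proposition~\ref{prp-excess} and Sobolev's inequality, $\|\phi-\psi_U\|_{L^6}\le C$. Since $0\le\psi_U\le1$ and $|\Delta\phi|\le1$, interior estimates give $|\phi|+|\nabla\phi|\le C$.

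Let $U'\triangle U$ lie in a unit ball and have measure $s$. Choose $V'$ disjoint from $U'$ with $|V'|=|U'|$ and $|V'\triangle V|\le3s$. Then $I(U',V')\le I(U,V)+C\|\phi\|_\infty s+Cs^{5/3}$. By scaling and \eqref{eq-upper}, $F(U',V')\ge e(|U'|)\ge e(m)-Cs$. Hence $P(U)\le P(U')+\Lambda s$, and in particular $|H|\le\Lambda$.

By (K1), $\phi\ge0$ and $V=\{\phi>0\}\setminus\overline U$, and the constraint on $|V|$ can be dropped in \eqref{eq-min} as long as $U$ is bounded and open. Move both sets by the flow of a smooth compactly supported field $\mathbf v$. The first variation of $I$ is $2\int u\operatorname{div}(\phi\mathbf v)$. As $\phi$ and $\nabla\phi$ vanish almost everywhere in $\Omega_0$, we may replace $u$ by $2\chi_U-1$ and obtain $4\int_\Sigma\phi\,\mathbf v\cdot\nu$. So $\sigma H+4\phi$ is constant. Thus $H$ is uniformly bounded and Lipschitz, and Schauder estimates apply.

If $B_s(x)\subset U$, then $\phi(x)\ge s^2/6$ by comparison. If $x\in V$ and $\overline{B_s(x)}\cap\overline U=\emptyset$, then $\phi-\frac16|\cdot-x|^2$ is harmonic in $V\cap B_s(x)$ and positive at $x$. As in the proof of \cite[Theorem 2.4]{BKR}, the maximum principle gives $\sup\phi\ge s^2/6$. In both cases $s\le C$.
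\end{proof}

\begin{proposition}[Two nested sheets]\label{prp-sheets}
Consider minimizers $(U,V)$ along a sequence $m\to\infty$, and let $\e:=\sqrt{8\pi/m}$. After passing to a subsequence and translating, $U=U_1\setminus\overline{U_2}$, where $U_2\Subset U_1$ are bounded open sets with smooth connected boundaries $\Sigma_2,\Sigma_1$, and:
\begin{enumerate}
\item $\sup_{\p U}|A|\to0$ and $\dist(\Sigma_1,\Sigma_2)>\frac32$;
\item for $i=1,2$, the surfaces $\e\Sigma_i$ stay in a fixed ball and converge as varifolds to $\p B_1$, and $|\e U_i|\to|B_1|$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the defect does not concentrate.} By Lemma~\ref{lem-unif} we may apply Proposition~\ref{prp-liminf} with $E=U$. We have $\e^2P(U)\to8\pi$, so one of the boundedly many components of $\e\tS$ has area at least $c>0$. We translate so that it contains the origin. Its diameter is bounded, and thus $S\ne0$. By \eqref{eq-upper}, (V2) and (V4),
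\[
 \frac{112\pi}{15}\ge\limsup\int f\ge\BB(S)\ge\frac7{15}\int|H|^2\dd\|S\|\ge\frac{112\pi}{15}.
\]
Hence $S$ is a round sphere of multiplicity one. By \eqref{eq-liminf}, the images of $f\dd x$ under $x\mapsto\e x$ converge to $2Q(A)\|S\|$ with no loss of mass. This measure has no atoms. So for any sequence of Borel sets $O$,
\begin{equation}\label{eq-noconc}
 \int_Of\to0\qquad\text{if }\diam(\e O)\to0\ \text{ or }\ \dist(\e O,0)\to\infty .
\end{equation}

\smallskip
\emph{Step 2: local structure.} By \eqref{eq-noconc} and Lemma~\ref{lem-smooth}(iii), every limit of translates of $U$ is a stack. By Lemma~\ref{lem-unif} the boundaries converge locally in $C^2$. Hence $\sup|A|\to0$, and different components of $\Sigma=\p U$ have distance at least $2-o(1)$.

Suppose that a limit stack contained a closed unit ball in its interior. Then, after translation, we would have $\psi_U=1$, and so $-\Delta w=1$, on a fixed small ball. This is impossible, since $\nabla w\to0$ in $L^2$ there by \eqref{eq-noconc}. So every limit stack is a union of slabs of thickness exactly $2$.

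\smallskip
\emph{Step 3: $\Sigma$ has at most two components.} Let $\Gamma$ be a component of $\tS$. By (V1) and \eqref{eq-curv}, $\int_{\Gamma+B_2}f\ge c$. By \eqref{eq-noconc} and (V1), $\e\Gamma$ stays in a fixed ball, and its diameter and area are bounded below. Along a subsequence it converges to a nonzero integral varifold which is bounded by $2S$ and has normal mean curvature. This varifold is stationary in the sphere $S$, so by the constancy theorem \cite[Theorem 41.1]{Sim83} it equals $S$ or $2S$. By Step~2, the corresponding component of $\e\Sigma$ has the same limit.

The limits of all components add up to $2S$. So $\Sigma$ has at most two components, and $2\Ha(S)=\lim\e^2P(U)=8\pi$. After a translation, $S=\p B_1$.

\smallskip
\emph{Step 4: conclusion.} Let $U'$ be a component of $U$. By Step~2, near each of its points $U'$ is the region between two sheets which are $C^2$-close to parallel planes at distance $2$. In this region the distances $d',d''$ to the two sheets are smooth and have almost opposite gradients. The set $\mathcal M$ of points of $U'$ with more than one nearest point on $\p U'$ is locally $\{d'=d''\}$, so it is a closed embedded surface inside $U'$. A normal segment from one sheet to the other crosses $\mathcal M$ once, transversally. If $\p U'$ were connected, we could close this segment by a path in $\p U'$ and obtain a loop which crosses a closed surface in $\R^3$ exactly once. This is impossible.

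So each component of $U$ has at least two boundary components. By Step~3, $U$ is connected and has exactly two, each converging after rescaling to $S$. Thus $U=U_1\setminus\overline{U_2}$. Finally, (V3), applied to the two components of $\e\tS$, shows that the regions they enclose converge to $B_1$. These regions differ from $\e U_i$ by a volume $O(\e)$.
\end{proof}

\section{Proof of the spherical symmetry}\label{sec-symmetry}

For a smooth closed connected surface $\Gamma$ of area $4\pi R^2$, with average mean curvature $\bar H$, we use the scale invariant quantities
\begin{equation}\label{eq-XY}
 X:=\frac1R\int_\Gamma H-8\pi,\qquad Y:=\int_\Gamma(H-\bar H)^2,\qquad\delta^2:=\int_\Gamma|A^\circ|^2 .
\end{equation}
For convex surfaces $X\ge0$ by Minkowski's inequality. We do not know that our surfaces are convex, and use the following substitute. The volume estimate in it is due to R\"oger and Sch\"atzle \cite{RS}.

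\begin{lemma}[Nearly round spheres]\label{lem-round}
Let $\Gamma=\p E$ have genus zero, with $E$ bounded, and let $|X|+Y$ be sufficiently small. Then
\[
 2\delta^2\le Y+5X_+,\qquad X\ge-C\delta^3,\qquad0\le|B_R|-|E|\le CR^3\delta^2 .
\]
\end{lemma}

\begin{proof}
Let $R=1$. By the Gauss--Bonnet theorem,
\[
 2\delta^2=\int_\Gamma H^2-16\pi=Y+4X+\frac{X^2}{4\pi}.
\]
This gives the first inequality, and also $X\le\delta^2$. By \cite[Theorem 1.1]{DM}, $\int_\Gamma|A-\mathrm{Id}|^2\le C\delta^2$; the orientation is the outer one because $\bar H$ is close to $2$.

Consider the map $y\mapsto y-\nu(y)$ on $\Gamma$. Its area is $\int_\Gamma|\det(\mathrm{Id}-A)|\le C\delta^2$. By Minkowski's formulas $\int H\,y\cdot\nu=8\pi$ and $\int K\,y\cdot\nu=\frac12\int H$, its algebraic volume is
\[
 \frac13\int_\Gamma(y\cdot\nu-1)(1-H+K)=|E|-\frac{4\pi}3+\frac X2 .
\]
Smooth maps of the sphere into $\R^3$ satisfy the isoperimetric inequality $36\pi(\text{volume})^2\le(\text{area})^3$ \cite{Rad}. Hence $X=2(|B_1|-|E|)+O(\delta^3)$. As $|E|\le|B_1|$, the remaining inequalities follow.
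\end{proof}

We use the radial profiles $p_{R,\mu}$, their energies $\LL(R,\mu)$, and the vesicles constructed in the Appendix.

\begin{proof}[Proof of Theorem~\ref{thm-vesicle}]
We show that every sequence of minimizers with $m\to\infty$ has a subsequence consisting of translates of vesicles from Lemma~\ref{lem-vesicle}. Then every minimizer of large mass is such a vesicle, and the uniqueness and the expansions follow from that lemma.

Let $R=\e^{-1}=\sqrt{m/8\pi}$, and let $U_i,\Sigma_i$ be as in Proposition~\ref{prp-sheets}. Define $R_i$ by $\Ha(\Sigma_i)=4\pi R_i^2$, so that $R_i/R\to1$. Let $X_i,Y_i,\delta_i$ be the quantities \eqref{eq-XY} for $\Sigma_i$.

\smallskip
\emph{Step 1: a lower bound which is exact for vesicles.} Let $|\mu-1|\le\mu_0$, with $\mu_0$ from Lemma~\ref{lem-mono}. Let $d_i$ be the signed distance to $\Sigma_i$, negative in $U_i$, and put
\[
 \psi_i:=p_{R_i,\mu}(R_i+d_i),\qquad\psi:=\min\{\psi_1,\mu-\psi_2\}.
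\]
Since $\mu\chi_U=\min\{\mu\chi_{U_1},\mu-\mu\chi_{U_2}\}$ almost everywhere,
\[
 M_\mu(U,\psi)\le M_\mu(U_1,\psi_1)+M_\mu(U_2,\psi_2).
\]
Because $\dist(\Sigma_1,\Sigma_2)>\frac32$, the function $\psi$ is constant on each $\Sigma_i$. By Lemma~\ref{lem-unif}, so is $H+3(\phi-\psi)$, and therefore $Y_i\le9\int_{\Sigma_i}(\phi-\psi)^2$.

We now use screening. The function $\phi-\psi$ is supported within distance $C$ of $\p U$. By \eqref{eq-growth}, its support occupies a volume at most $CL^2$ in any ball of radius $L\ge1$. So for a fixed large $L$ it vanishes on half of every such ball. The trace and Poincar\'e inequalities give
\[
 \int_{\p U\cap B_1(y)}(\phi-\psi)^2\le C\int_{B_L(y)}|\nabla(\phi-\psi)|^2\qquad\text{for }y\in\p U .
\]
Summing over a covering, $Y_1+Y_2\le C\int|\nabla(\phi-\psi)|^2$ with $C$ independent of $m$ and $\mu$. Lemma~\ref{lem-dual} and Lemma~\ref{lem-mono}(iii) now give
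\begin{equation}\label{eq-main}
 e(m)\ge2\mu m+\sum_{i=1}^2\Bigl(\LL(R_i,\mu)+\kappa_iX_i+cY_i+\gen\Sigma_i\Bigr)+\frac12\int|\nabla(\phi-\psi)|^2,
\end{equation}
where $\kappa_i\in[1,2]$, and $c>0$ is independent of $m$ and $\mu$.

\smallskip
\emph{Step 2: the sheets are nearly umbilical spheres.} On $\Gamma=\Sigma_i/R_i$, Proposition~\ref{prp-sheets}(ii) gives
\[
 \int_\Gamma|\nu-y|^2=4\pi-6R_i^{-3}|U_i|+\int_\Gamma|y|^2\to0 .
\]
We have $X_i=\int_\Gamma H\,\nu\cdot(\nu-y)$ and $\|H\|_{L^2(\Gamma)}\le C(1+|X_i|)+\sqrt{Y_i}$. Hence $|X_i|\le o(1)(1+\sqrt{Y_i})$. Take $\mu=1$ in \eqref{eq-main}. Since $\LL(R_i,1)\to56\pi/15$, comparison with \eqref{eq-upper} yields
\[
 \sum_{i=1}^2\bigl(cY_i-o(1)\sqrt{Y_i}+\gen\Sigma_i\bigr)\le o(1).
\]
So both surfaces eventually have genus zero, and $X_i,Y_i\to0$. Lemma~\ref{lem-round} then shows that $\delta^2:=\delta_1^2+\delta_2^2\to0$, and that for large $m$ and any $\kappa_i\in[1,2]$
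\begin{equation}\label{eq-coercive}
 \sum_{i=1}^2(\kappa_iX_i+cY_i)\ge\sum_{i=1}^2\bigl((X_i)_++cY_i-C\delta_i^3\bigr)\ge c'\delta^2,
\end{equation}
with a fixed $c'>0$.

\smallskip
\emph{Step 3: comparison with the vesicle of the same perimeter.} Let $a:=P(U)/m$, which tends to $1$. Let $\rho_1,\rho_2,\mu$ be given by Lemma~\ref{lem-vesicle} for this $a$. Then $\rho_1^2+\rho_2^2=R_1^2+R_2^2$, so $\rho_1-R_1$ and $R_2-\rho_2$ have the same sign. Also $|B_{\rho_1}|-|B_{\rho_2}|=m=|U_1|-|U_2|$. The volume estimate in Lemma~\ref{lem-round} gives
\[
 \bigl|(\rho_1^3-R_1^3)+(R_2^3-\rho_2^3)\bigr|\le CR^3\delta^2,\qquad\text{and hence}\qquad|\rho_i-R_i|\le CR\delta^2 .
\]
In $\sum_i(\LL(\rho_i,\mu)-\LL(R_i,\mu))$ the quadratic terms of \eqref{eq-L} cancel. What remains is
\[
 \mu^{5/2}\sum_{i=1}^2\bigl(\gamma(\mu/\rho_i^2)-\gamma(\mu/R_i^2)\bigr)=O(R^{-2}\delta^2).
\]
The vesicle is a competitor in \eqref{eq-min}, so $e(m)\le2\mu m+\sum_i\LL(\rho_i,\mu)$. With \eqref{eq-main} for this value of $\mu$, and with \eqref{eq-coercive}, we arrive at
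\[
 c'\delta^2+\frac12\int|\nabla(\phi-\psi)|^2\le CR^{-2}\delta^2 .
\]
For large $m$ this forces $\delta=0$ and $\phi=\psi$. So $\Sigma_i$ is a round sphere of radius $R_i=\rho_i$, with some center $x_i$.

Let $r_*:=r_-(\rho_1,\mu)=r_+(\rho_2,\mu)$. If $x_1\ne x_2$, then $B_{r_*}(x_1)\setminus\overline{B_{r_*}(x_2)}$ is a nonempty open subset of $U$ on which $\phi=\psi=\mu$. This contradicts $-\Delta\phi=1$. So the spheres are concentric, $\phi=\psi_1-\psi_2$ is the potential of the vesicle, and $(U,V)$ is that vesicle.
\end{proof}

\appendix
\section{Spherical monolayers and vesicles}

Expansions of the energy of radial configurations were computed in \cite{GP,DSX}. We need an exact formula, in which a monolayer is parametrized by the drop $\mu$ of the potential across it.

\begin{lemma}[Monolayers]\label{lem-mono}
There are $R_0,\mu_0>0$ and a function $\gamma$, analytic near $0$ with $\gamma(0)=56\pi/15$, such that the following holds for $R\ge R_0$ and $|\mu-1|\le\mu_0$.
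\begin{enumerate}
\item There are radii $r_\pm(R,\mu)=R\pm\sqrt\mu-\mu/R+O(R^{-2})$, with $|r_\pm-R|<\frac32$, for which the charge $\chi_{\{r_-<|x|<R\}}-\chi_{\{R<|x|<r_+\}}$ is neutral and its potential $p_{R,\mu}(|x|)$ decreases from $\mu$ on $B_{r_-}$ to $0$ outside $B_{r_+}$. The functions $r_\pm-R$ are smooth in $(\mu,1/R)$ up to $1/R=0$.
\item The energy $\LL(R,\mu):=4\pi\sigma R^2-M_\mu(B_R,p_{R,\mu})$ is given by
\begin{equation}\label{eq-L}
 \LL(R,\mu)=4\pi\sigma(1-\mu^{3/2})R^2+\mu^{5/2}\gamma(\mu/R^2).
\end{equation}
\item Let $E$ be a bounded open set with smooth connected boundary $\Gamma$ of area $4\pi R^2$, on which $|A|\le\frac12$. Let $d$ be the signed distance to $\Gamma$, negative in $E$. Then, with $X$ as in \eqref{eq-XY} and some $\kappa=\kappa(R,\mu)\in[1,2]$,
\[
 \sigma P(E)-M_\mu\bigl(E,p_{R,\mu}(R+d)\bigr)\ge\LL(R,\mu)+\kappa X+\gen\Gamma .
\]
\end{enumerate}
\end{lemma}

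\begin{proof}
(i) For $r_\pm=R(1\pm s)^{1/3}$ the charge $u$ in the statement is neutral. By Newton's theorem its potential $p$ is radially nonincreasing, vanishes outside $B_{r_+}$, and on $B_{r_-}$ has the constant value
\[
 \mu=R^2-\frac{r_-^2+r_+^2}2=R^2\Bigl(\frac{s^2}9+\frac{7s^4}{243}+\dots\Bigr).
\]
For large $R$ and $0\le\mu\le2$ this can be inverted as $s=\frac{3\sqrt\mu}R\bigl(1-\frac76\frac\mu{R^2}+\dots\bigr)$, where the bracket is analytic in $\mu/R^2$. This gives (i).

(ii) Let $m_+:=\frac{4\pi}3R^3s$ be the positive charge. For every $\psi$ and $\mu'$ we have
\[
 \int|\nabla\psi|^2\ge2\int u\psi-\int|\nabla p|^2,\qquad|\psi-\mu'\chi_{B_R}|\ge u\,(\mu'\chi_{B_R}-\psi).
\]
So $M_{\mu'}(B_R,\psi)\ge2\mu'm_+-\int|\nabla p|^2$, with equality for $(\psi,\mu')=(p,\mu)$. It follows that $M(R,\mu):=M_\mu(B_R,p)$ is the minimum of $M_\mu(B_R,\cdot)$, and that it is convex in $\mu$ with derivative
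\[
 \p_\mu M=2m_+=8\pi R^2\sqrt\mu\,\Bigl(1-\frac76\frac\mu{R^2}+\dots\Bigr).
\]
Integrating from $M(R,0)=0$ gives \eqref{eq-L}.

(iii) Let $\mathsf c(t):=p'(R+t)^2+2|p(R+t)-\mu\chi_{\{t<0\}}|$ and $\mathsf c_i:=\int t^i\mathsf c(t)\dd t$. The function $\mathsf c$ is nonnegative and supported in $(-\frac32,\frac32)$, where $1+Ht+Kt^2>0$. Every point $x$ has the form $y+d(x)\nu(y)$ with $y\in\Gamma$. By the area formula and the Gauss--Bonnet theorem,
\begin{align*}
 M_\mu\bigl(E,p(R+d)\bigr)=\int\mathsf c(d(x))\dd x&\le\int_\Gamma(\mathsf c_0+\mathsf c_1H+\mathsf c_2K)\\
 &=M(R,\mu)+\mathsf c_1R\,X-4\pi\mathsf c_2\gen\Gamma .
\end{align*}
It remains to evaluate the coefficients as $R\to\infty$ and $\mu\to1$. In this limit $\mathsf c\to2(1-|t|)_+^2$ uniformly, so $4\pi\mathsf c_2\to8\pi/15>1$. Using the same profile around a ball of radius $R'$ near $R$, we get $4\pi(\mathsf c_0R'^2+2\mathsf c_1R'+\mathsf c_2)\ge M(R',\mu)$, with equality at $R'=R$. The derivatives at $R$ therefore agree, and
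\[
 4\pi(\mathsf c_1R+\mathsf c_2)=M-\frac R2\,\p_RM\to-\frac{56\pi}{15}.
\]
Hence $\kappa:=-\mathsf c_1R\to16/15$, which proves (iii).
\end{proof}

\begin{lemma}[Vesicles]\label{lem-vesicle}
There is $a_0>0$ such that the following holds for large $m=8\pi R^2$. For $|a-1|\le a_0$ there are $\rho_{1,2}=\sqrt a\,R\pm a^{-1}+O(R^{-1})$ and $\mu=a^{-2}+O(R^{-2})$ with
\[
 4\pi(\rho_1^2+\rho_2^2)=am,\qquad|B_{\rho_1}|-|B_{\rho_2}|=m,\qquad r_-(\rho_1,\mu)=r_+(\rho_2,\mu).
\]
The vesicle $U=B_{\rho_1}\setminus B_{\rho_2}$, $V=(B_{r_+(\rho_1,\mu)}\setminus B_{r_-(\rho_2,\mu)})\setminus U$ has $|V|=m$, potential $p_{\rho_1,\mu}-p_{\rho_2,\mu}$, and energy
\[
 F_m(a)=2\mu m+\LL(\rho_1,\mu)+\LL(\rho_2,\mu).
\]
The function $F_m$ has a unique minimum point in $[1-a_0,1+a_0]$. At this point $a=1+O(R^{-2})$ and $F_m(a)=2m+\frac{112\pi}{15}+O(1/m)$.
\end{lemma}

\begin{proof}
Put $\e=1/R$ and $\rho_{1,2}=\rho\pm\tau$. The first two conditions read $\e\rho=\sqrt{a-\e^2\tau^2}$ and $a\tau-\frac23\e^2\tau^3=1$. By Lemma~\ref{lem-mono}(i), the third has the form $\tau=\sqrt\mu+O(\e^2)$, with a smooth remainder. The implicit function theorem gives solutions $\tau=a^{-1}+O(\e^2)$ and $\mu=a^{-2}+O(\e^2)$, smooth in $(a,\e)$ near $(1,0)$.

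By the third condition, $\chi_U-\chi_V$ is the difference of the charges of the two monolayers, whose supports meet only on a sphere. So $|V|=|U|$ and $\phi=p_{\rho_1,\mu}-p_{\rho_2,\mu}$. This function takes values in $[0,\mu]$ and vanishes in $\Omega_0$. Lemma~\ref{lem-dual} with $\psi=\phi$ gives the formula for $F_m$.

By \eqref{eq-L},
\[
 \frac{F_m(a)}m=\Bigl[2\mu+\sigma a(1-\mu^{3/2})\Bigr]+\frac{\e^2}{8\pi}\,\mu^{5/2}\bigl(\gamma(\mu/\rho_1^2)+\gamma(\mu/\rho_2^2)\bigr).
\]
This is a smooth function of $(a,\e)$, and it equals $\frac43a+\frac23a^{-2}+O(\e^2)$. By smoothness, the error is also $O(\e^2)$ in $C^2$ with respect to $a$. So $F_m$ is strictly convex for small $\e$, and at its minimum point $a=1+O(\e^2)$ and $\mu=1+O(\e^2)$. The square bracket has a critical point at $(a,\mu)=(1,1)$, so it equals $2+O(\e^4)$ at the minimum. The expansion follows.
\end{proof}

\end{document}
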